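\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\sX}{\mathcal X}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sK}{\mathcal K}
\newcommand{\sA}{\mathcal A}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gam}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\one}{\mathbf 1}
\newcommand{\ol}{\overline}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ceff}{C_{\mathrm{eff}}}
\DeclareMathOperator{\Cpc}{Cap}

\begin{document}

\title{Stability of the elliptic Harnack inequality for $p$-energies}
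\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $1<p<\infty$, on a complete locally compact length space or a complete doubling space, the elliptic Harnack inequality survives a perturbation of the $p$-energy by a factor $\Lambda$, with the optimal constant $\exp(C\Lambda^{1/p})$. We characterize the inequality by capacities, and show that the dumbbell condition of Barlow and Murugan's problem does not imply it.
\end{abstract}

\section{Introduction}

Let $a(x)$ be a measurable field of symmetric matrices on $\bR^n$ with eigenvalues in $[1,\Lambda]$. Moser \cite{Mo} proved that non-negative solutions of $\operatorname{div}(a\nabla h)=0$ satisfy an elliptic Harnack inequality (EHI). Bombieri and Giusti \cite{BG} obtained the optimal constant $\exp(C\sqrt\Lambda)$. Linearity is not needed for the EHI: Serrin \cite{Se} treated equations of $p$-Laplace type, and DiBenedetto and Trudinger \cite{DT} treated quasiminimizers. Such proofs rest on volume doubling and a Poincar\'e inequality, and extend to metric spaces with these properties \cite{KS}.

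A space can satisfy the EHI without either property, and it was long unknown whether the EHI is itself stable under bounded perturbations of the energy. After a partial result of Bass \cite{Bas}, Barlow and Murugan \cite[Theorem 1.3]{BM} proved stability for strongly local Dirichlet forms on length spaces, under two assumptions of local regularity. Barlow, Chen and Murugan \cite{BCM} removed these assumptions and also allowed complete doubling spaces. They showed by example that some condition on the metric is necessary. Both papers use the Green function to construct a new doubling measure, for which Poincar\'e and cutoff Sobolev inequalities hold. Eriksson-Bique \cite{EB} has since shown, for all $p>1$, that under volume doubling and a Poincar\'e inequality the cutoff Sobolev inequality follows from a capacity upper bound.

For $p\ne2$ the symmetry of the Green function, the additivity of harmonic measure and the heat kernel are all unavailable. The closest results that we know are due to Yang \cite{Y1,Y2}. On volume doubling spaces with a chain condition, he shows that the Poincar\'e and cutoff Sobolev inequalities are together equivalent to the EHI combined with two-sided capacity bounds, a Harnack inequality on annuli, and two regularity hypotheses. This gives stability within that class.

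Here we prove stability for all $p$ from the EHI alone, and determine the growth of the constant. Throughout, $1<p<\infty$, and $(\sX,d)$ is a complete, locally compact, connected metric space with more than one point. We assume that \emph{either $\sX$ is a length space, or it is metric doubling} (MD), meaning that every ball is covered by a bounded number of balls of half the radius. We fix a Radon measure $m$ with full support and a $p$-energy $(\sE,\sF)$ with energy measures $\Gam(f)$. The definitions are in Section \ref{s:def}. The main examples are $d\Gam(f)=|\nabla f|^p\,dm$ on a manifold or cable system and, for $p=2$, any strongly local regular Dirichlet form. Balls are open, $\lambda B(x,r)$ means $B(x,\lambda r)$, and suprema and infima of functions are essential ones.

\begin{definition}
The energy $\sE$ satisfies the \emph{EHI} if there are $A_H,C_H>1$ such that $\sup_Bh\le C_H\inf_Bh$ for every ball $B$ and every $h\ge0$ harmonic in $A_HB$.
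\end{definition}

Our main result is the following.

\begin{theorem}\label{t:main}
Suppose that $(\sE,\sF)$ satisfies the EHI. There are constants $A$ and $C$ with the following property. If $\Lambda\ge1$ and $(\sE',\sF)$ is a $p$-energy with
\begin{equation}\label{e:comp}
\sE(f)\le\sE'(f)\le\Lambda\,\sE(f)\qquad\text{for all }f\in\sF,
\end{equation}
then for every ball $B$ and every $h\ge0$ which is $\sE'$-harmonic in $AB$,
\[
\sup_Bh\le\exp\big(C\Lambda^{1/p}\big)\inf_Bh .
\]
The constants depend only on $p$, $A_H$, $C_H$ and, if $\sX$ is not a length space, its doubling constant. For each $p$ the order $\Lambda^{1/p}$ is optimal.
\end{theorem}

Behind this is a characterization which involves no auxiliary measure or scale function. We write $\Cpc_V(E)$ for the capacity of $E$ relative to $V$, and $\Ceff(E,F;V)$ for the conductance between $E$ and $F$ inside $V$.

\begin{theorem}\label{t:char}
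The following are equivalent.

\noindent{\rm(a)} The EHI holds.

\noindent{\rm(b)} {\rm(MD)} holds, and there are $A\ge4$ and $C$ such that for every ball $B$ with $2AB\neq\sX$, and all Borel sets $E,F\subset2B$ of positive measure,
\begin{gather}
\Cpc_{AB}(2B)\le C\Cpc_{AB}(B),\tag{CD}\\
0<\min\{\Cpc_{AB}(E),\Cpc_{AB}(F)\}\le C\,\Ceff(E,F;AB).\tag{CP}
\end{gather}
{\rm(c)} There are constants $A'$ and $C(Q)$, $Q\ge1$, such that $\sup_Bu\le C(Q)\inf_Bu$ for every ball $B$ and every $Q$-quasiminimizer $u\ge0$ in $A'B$.
\end{theorem}

One can regard (CD) and (CP) as volume doubling and the Poincar\'e inequality, with capacity in place of volume. For manifolds we obtain a statement with no hypothesis on curvature or volume.

\begin{corollary}\label{c:man}
Let $M$ be a complete connected Riemannian manifold whose $p$-harmonic functions satisfy the EHI.

\noindent{\rm(a)} The same is true for every Riemannian metric on $M$ which is uniformly comparable to the given one.

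\noindent{\rm(b)} The EHI holds for weak solutions of $\operatorname{div}\sA(x,\nabla u)=0$ whenever $\langle\sA(x,\xi),\xi\rangle\ge|\xi|^p$ and $|\sA(x,\xi)|\le K|\xi|^{p-1}$.
\end{corollary}

Condition (CP) concerns arbitrary sets. Barlow and Murugan \cite[Problem 7.7]{BM}, refining a question in \cite{B}, asked whether it is enough to compare conductances between balls. Precisely, they asked whether the EHI follows from their \emph{dumbbell condition}, together with (MD) and a local regularity condition (LR). The answer is no.

\begin{theorem}\label{t:dumb}
There is a smooth weight $w>0$ on $\bR^3$ such that the Dirichlet form $\int|\nabla f|^2w\,dx$ on $L^2(w\,dx)$ satisfies {\rm(LR)}, {\rm(MD)} and the dumbbell condition, but not the EHI.
\end{theorem}

\begin{remark}
(1) For $p=2$, Theorem \ref{t:main} without the estimate of the constant is \cite[Theorem 1.3 and Corollary 1.4]{BCM}. Connectedness is no restriction, since the indicator of an open and closed set is harmonic. Replacing $m$ by a comparable measure, as in \cite{BM}, changes none of our definitions.

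\noindent(2) We do not treat rough isometries.
\end{remark}

The argument is organized as follows. In Section \ref{s:con} we show that the equilibrium potential of a ball is bounded below on the double ball, and deduce (MD), (CD) and (CP). In Section \ref{s:dg} we run De Giorgi's iteration with level sets measured by capacity. The gain usually supplied by a Sobolev inequality comes from choosing one thin shell among many. Section \ref{s:opt} refines this to obtain the optimal constant. Section \ref{s:ex} contains the examples, and Section \ref{s:dumb} the proof of Theorem \ref{t:dumb}.

The letters $c,C$ denote positive constants whose values may vary. They never depend on $Q$ or $\Lambda$ unless this is indicated.

\section{Metric measure spaces with $p$-energy}\label{s:def}

Under our assumptions closed balls are compact, and a length space is geodesic.

\begin{definition}\label{d:en}
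A \emph{$p$-energy} consists of a vector space $\sF$ of Borel functions in $L^p(m)$, closed under $f\mapsto|f|$ and $f\mapsto f\wedge1$, and finite Borel measures $\Gam(f)$, $f\in\sF$. Writing $\sE(f)=\Gam(f)(\sX)$, we require the following.
\begin{itemize}
\item[(E1)] For each Borel set $V$, $f\mapsto\Gam(f)(V)^{1/p}$ is a seminorm.
\item[(E2)] $\Gam(f)(\{f=t\})=0$ for $t\in\bR$. If $f\le t$ holds $m$-a.e.\ on an open set, then it holds $\Gam(g)$-a.e.\ there for every $g\in\sF$.
\item[(E3)] If $K$ is compact and $U\supset K$ is open, there is a \emph{cutoff function} $\eta\in\sF$ with $0\le\eta\le1$, equal to $1$ near $K$, and with compact support in $U$.
\item[(E4)] If $f_n\in\sF$, $f_n\to f$ in $L^p$ and $\liminf\sE(f_n)<\infty$, then $f$ has a version in $\sF$, and $\sE(f)\le\liminf\sE(f_n)$.
\end{itemize}
\end{definition}

Similar axioms are used in \cite{EB,Y2}. We identify functions which agree outside a set that is null for $m$ and for all $\Gam(g)$. For open $U$, let $\sF_c(U)$ consist of the $f\in\sF$ with compact support in $U$. Let $\sF_\loc(U)$ consist of the functions which agree near each point of $U$ with an element of $\sF$. This is a vector lattice containing the constants.

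By (E1) and (E2), $\Gam(f)=\Gam(g)$ on $\{f-g=t\}$. We use this locality constantly. It shows that $\Gam$ extends to $\sF_\loc(U)$, that $d\Gam(\Phi(f))=|\Phi'(f)|^p\,d\Gam(f)$ for piecewise linear $\Phi$, and that
\begin{equation}\label{e:lat}
\Gam(f\vee g)+\Gam(f\wedge g)=\Gam(f)+\Gam(g).
\end{equation}

\begin{lemma}\label{l:glue}
If $u\in\sF_\loc(\sX)$ has compact support, then $u\in\sF$.
\end{lemma}

\begin{proof}
We may assume $u\ge0$. Choose finitely many open sets $U_i$ on which $u=f_i\in\sF$, and cutoff functions $\eta_i\in\sF_c(U_i)$ such that the sets $\{\eta_i=1\}$ cover the support of $u$. Then $u\wedge n=\max_i(|f_i|\wedge n\eta_i)$ is in $\sF$, with energy at most $\Gam(u)(\sX)<\infty$. Now use (E4).
\end{proof}

In particular, a bounded element of $\sF_\loc(U)$ agrees with an element of $\sF$ on any given compact subset of $U$. The next lemma is Le Jan's domination principle \cite{LJ}, with the usual proof by oscillating functions.

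\begin{lemma}\label{l:dom}
If \eqref{e:comp} holds, then $\Gam(f)\le\Gam'(f)\le\Lambda\Gam(f)$ for all $f\in\sF$.
\end{lemma}

\begin{proof}
By truncation we may take $f$ bounded. With $K,U,\eta$ as in (E3), let $g_n=\eta\wedge\operatorname{dist}(f,\frac2n\bZ)$. Then
\[
\Gam(f)(K)\le\sE(g_n)\le\Gam(f)(U)+\Gam(\eta)(\{0<\eta\le1/n\}),
\]
and the last term tends to $0$. The same holds for $\Gam'$. Apply \eqref{e:comp} to $g_n$, and use regularity of the measures.
\end{proof}

\begin{definition}
A function $u\in\sF_\loc(U)$ is a \emph{$Q$-quasiminimizer} in $U$ if
\[
\Gam(u)(\{\vp\ne0\})\le Q\,\Gam(u+\vp)(\{\vp\ne0\})\qquad\text{for all }\vp\in\sF_c(U).
\]
It is \emph{harmonic} if this holds with $Q=1$. For open $V$ and Borel $E,F$ we set
\begin{align*}
\Cpc_V(E)&=\inf\{\sE(f):f\in\sF_c(V),\ f\ge1\ m\text{-a.e.\ on }E\},\\
\Ceff(E,F;V)&=\inf\{\Gam(u)(V):u\in\sF,\ u\ge1\text{ on }E,\ u\le0\text{ on }F,\ m\text{-a.e.}\}.
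\end{align*}
\end{definition}

In both infima we may restrict to functions with values in $[0,1]$. Capacity is subadditive in $E$ by \eqref{e:lat}, and decreases as $V$ increases.

If $g_1,g_2\in L^p$, then $\sE$ attains its minimum on $\{f\in\sF:g_1\le f\le g_2\}$ whenever this set is non-empty. Indeed, by Mazur's lemma some convex combinations of a minimizing sequence converge in $L^p$, and (E1) and (E4) apply. Let $D$ be bounded and open, let $K$ be Borel with $\ol K\subset D$, and put
\[
\sK(K,D)=\{f\in\sF:\one_K\le f\le\one_D\ \ m\text{-a.e.}\}.
\]
By \eqref{e:lat} and (E4), the set of minimizers of $\sE$ in $\sK(K,D)$ is closed under maxima and increasing limits. So it has a largest element, which we call the \emph{potential} $\psi_{K,D}$. Truncating competitors shows that $\psi_{K,D}$ is harmonic in $D\setminus\ol K$.

\begin{lemma}[Comparison]\label{l:cmp}
Let $\psi=\psi_{K,D}$ and $\psi'=\psi_{K',D'}$, where $D\subset D'$, and let $\lambda>0$. Let $U,N$ be open sets with $\partial U\subset N$. If $\lambda\psi\le\psi'$ on $U\cap(K\cup N)$, then $\psi'\ge1\wedge\lambda\psi$ on $U$. In particular, if $\psi'\ge\lambda$ on $K$ and $\lambda\le1$, then $\psi'\ge\lambda\psi$.
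\end{lemma}

\begin{proof}
The function $\vp=\one_U(\lambda\psi-\psi')_+$ vanishes on $K\cup N$, and is in $\sF$ by Lemma \ref{l:glue}. By locality,
\[
\sE(\psi'+\vp)+\sE(\lambda\psi-\vp)=\sE(\psi')+\sE(\lambda\psi).
\]
Since $\psi-\vp/\lambda\in\sK(K,D)$, we get $\sE(\psi'+\vp)\le\sE(\psi')$. So $1\wedge(\psi'+\vp)$ is a minimizer in $\sK(K',D')$, and it equals $\psi'$ by maximality. For the last assertion take $U=\sX$ and $N=\emptyset$.
\end{proof}

\begin{lemma}\label{l:bump}
Let $\psi=\psi_{K,D}$, let $V\supset\ol D$ be open, and let $u\in\sF$ with $u\ge\one_K$. Then $\Gam(u\vee\psi)(V)\le\Gam(u)(V)$, and for $\theta>0$,
\[
\Cpc_V(\{u=0\}\cap\{\psi\ge\theta\})\le(2/\theta)^p\,\Gam(u)(V).
\]
\end{lemma}

\begin{proof}
As $u\wedge\psi\in\sK(K,D)$, \eqref{e:lat} gives $\sE(u\vee\psi)\le\sE(u)$. The two functions agree off $\ol D$, so the first claim follows. For the second, test with $(u\vee\psi-u)/\theta\in\sF_c(V)$.
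\end{proof}

\section{Consequences of the EHI}\label{s:con}

In this section we assume the EHI, and apply it only to bounded functions. By the usual oscillation argument bounded harmonic functions have continuous versions, which we use.

\begin{lemma}\label{l:pos}
Let $\psi=\psi_{K,D}$ with $m(K)>0$. Then $\chi=\one_{\{\psi>0\}}$ is harmonic in $D$. If $\ol D\neq\sX$, then $\Cpc_D(K)\ge\sE(\psi)>0$.
\end{lemma}

\begin{proof}
Let $\eta\in\sF_c(D)$ be a cutoff function and $0<\eps<1$. Since $\psi\vee\eps\eta\in\sK(K,D)$, \eqref{e:lat} gives $\sE(\eps^{-1}\psi\wedge\eta)\le\sE(\eta)$. Letting $\eps\to0$ gives $\chi\eta\in\sF$. Thus $\chi\in\sF_\loc(D)$, and $\Gam(\chi)=0$ by (E2).

If $\sE(\psi)=0$, then $\psi$ is harmonic in $\sX$. By the EHI it cannot then equal $1$ on $K$ and $0$ on a non-empty open set.
\end{proof}

The key estimate is a nonlinear form of the hitting estimate \cite[Lemma 3.7]{BM}. The difficulty is that annuli need not be connected by short chains of balls. In the linear case this is overcome by the symmetry of the Green function \cite[Theorem 2]{B}.

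\begin{proposition}\label{p:hit}
There are $A_1>2$ and $\theta\in(0,1)$ such that $\psi_{B,A_1B}\ge\theta$ on $2B$ for every ball $B$. In a length space one can take $A_1=6$.
\end{proposition}

We scale the metric so that $B=B(x,1)$, and write $\psi=\psi_{B,A_1B}$.

\begin{proof}[Proof for doubling spaces]
Let $\delta=1/(4A_H)$, and let $Z$ be a maximal $\delta$-separated subset of $\sX\setminus B(x,3/4)$. Put $b_z=B(z,\delta)$, and join $z,z'\in Z$ by an edge if $b_z$ meets $b_{z'}$. Let $R_j=2A_H+1+2j$ and $Z_j=Z\cap B(x,R_j)$. By (MD), $\#Z_0\le N_0$ for a constant $N_0$. The components of the graph $Z_j$ induce a partition of $Z_0$, which becomes coarser as $j$ increases. So for some $j\le N_0$ the graphs $Z_j$ and $Z_{j+1}$ induce the same partition.

Set $A_1=R_{N_0}+1$, $D=B(x,R_j+1)$ and $G=\psi_{B(x,1/2),D}$. By Lemma \ref{l:pos} and the EHI, $G>0$ a.e.\ on $2B$. Also $G$ is harmonic in $A_Hb_z$ for each $z\in Z_j$.

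Let $\mathcal C$ be a component of $Z_{j+1}$ such that $U=\bigcup_{z\in\mathcal C}b_z$ meets $2B$. The balls $b_z$ with $z\in\mathcal C\cap Z_0$ cover $U\cap2B$. Their centres are connected within $Z_j$, which has bounded size. So the EHI gives $M>0$ with $cM\le G\le M$ on $U\cap2B$.

Every point of $\ol D\setminus B$ lies in some $b_z$ with $z\in Z_{j+1}$, and such a ball is either contained in $U$ or disjoint from it. Hence $\partial U\subset N:=B\cup(\sX\setminus\ol D)$. On $U\cap N$ we have $G/M\le\psi$, so Lemma \ref{l:cmp} gives $\psi\ge c$ on $U\cap2B$. These sets $U$ cover $2B\setminus B$.
\end{proof}

\begin{proof}[Proof for length spaces]
Take $A_1=6$. We may assume $B\ne\sX$. Chaining the EHI shows that if $h\ge0$ is harmonic in the $\delta$-neighbourhood of a curve $\gamma$ of length at most $6$, and $\delta\le1$, then
\begin{equation}\label{e:chain}
\max_\gamma h\le C^{1/\delta}\min_\gamma h .
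\end{equation}
Balls are connected. So by Lemma \ref{l:pos} and the EHI, if $D$ is a ball and $m(K)>0$, then $\psi_{K,D}>0$ throughout $D\setminus\ol K$.

\emph{Step 1: one good direction.} Let $G=\psi_{B(x,1/4),6B}$, and let $z$ maximize $G$ on $\{3/4\le d(x,\cdot)\le1\}$. Lemma \ref{l:cmp}, with $U=\{d(x,\cdot)>3/4\}$ and $N=B$, gives $\psi\ge1\wedge(G/G(z))$. Define
\[
e(w)=d(w,z)+d(z,x)-d(w,x).
\]
This function is $2$-Lipschitz, with $e(z)=0$ and $e(x)\ge3/2$. It does not decrease along a geodesic running towards $x$. Let $W=\{e<3/8\}\cap B(x,5)$. If $w\in W$ and $v$ lies on a geodesic from $w$ to $z$, then
\[
\tfrac38<d(z,x)-e(w)\le d(v,x)\le d(w,x)+e(w)<5+\tfrac38 .
\]
So \eqref{e:chain} gives $G(w)\ge cG(z)$, and therefore $\psi\ge c_1$ on $W$.

\emph{Step 2: the set $W$ is seen from $x$.} Put $s_k=\frac18+\frac1{8(k+1)}$ and $\delta_k=s_k-s_{k+1}$. For $k\ge1$ let
\[
K_k=\{e<s_k\}\cap B(x,3+s_k),\quad D_k=B(x,3+s_{k-1}),\quad H_k=\psi_{K_k,D_k},
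\]
and $h_k=H_k(x)$. By comparison,
\begin{equation}\label{e:qual}
1\ge h_k\ge\psi_{B(z,1/16),B(x,3)}(x)>0\qquad\text{for all }k .
\end{equation}
The potential $H=\psi_{K_{k+1},D_k}$ satisfies $H_{k+1}\le H\le H_k$. Let $U=\{e>s_k-\delta_k/2\}$. A geodesic from $w\in U\cap D_{k+1}$ to $x$ stays in $U\cap D_{k+1}$, so $H$ is harmonic in its $\delta_k/4$-neighbourhood. As $\delta_k\ge1/(48k^2)$, \eqref{e:chain} gives $H(w)\le C_1^{k^2}H(x)$. Hence
\[
H_{k+1}\le C_1^{k^2}h_k\quad\text{on }U .
\]
On $N=\{e<s_k\}\supset\partial U$ we have $H_k=1$ inside $D_{k+1}$, and $H_{k+1}=0$ outside it. So Lemma \ref{l:cmp} gives $H_{k+1}\le C_1^{k^2}h_kH_k$ on $U$. Evaluating at $x$,
\[
h_{k+1}\le C_1^{k^2}h_k^2 .
\]
Take logarithms, divide by $2^{k+1}$ and sum over $k\ge1$. By \eqref{e:qual}, $2^{-k}\log h_k\to0$, so $0\le\frac12\log h_1+3\log C_1$. Thus $h_1\ge C_1^{-6}$.

\emph{Step 3.} Since $K_1\subset W$, comparison gives $\psi\ge c_1H_1$. A geodesic from $y\in2B\setminus W$ to $x$ stays in $\{e\ge3/8\}$, and so at distance at least $3/32$ from $K_1$. By \eqref{e:chain}, $H_1(y)\ge ch_1$. Together with Step 1 this bounds $\psi$ below on $2B$.
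\end{proof}

Repeated use of Proposition \ref{p:hit} and Lemma \ref{l:cmp} gives
\begin{equation}\label{e:spread}
\psi_{B,2^{k-1}A_1B}\ge\theta^k\quad\text{on }2^kB,\qquad k\ge1 .
\end{equation}
In a length space we can also move a ball along a geodesic. Let $d(a,b)=t\ge8\rho$, and let $y$ lie on a geodesic from $a$ to $b$ with $d(y,b)=7\rho$. For $v$ between $a$ and $y$ on this geodesic, $B(v,6\rho)\subset B(a,t-\rho)$. Taking steps of length at most $\rho$, we obtain
\begin{equation}\label{e:move}
\psi_{B(a,\rho),B(a,t-\rho)}\ge\theta^{t/\rho}\quad\text{on }B(y,\rho).
\end{equation}

The next result extends \cite[Theorem 3.11]{BM} to all $p$.

\begin{theorem}\label{t:md}
A length space satisfying the EHI satisfies {\rm(MD)}, with a constant depending only on $p,A_H,C_H$.
\end{theorem}

\begin{proof}
Fix $t>0$, and put $\rho=t/256$ and $f_a=\psi_{B(a,\rho),B(a,t-\rho)}$. Let $d(a,b)=t$, and let $y$ be as in \eqref{e:move}. Then $f_a\ge\theta^{256}$ on $B(y,\rho)$, and $f_a=0$ on $B(b,\rho)\subset B(y,8\rho)$. Lemma \ref{l:bump}, and \eqref{e:spread} with $k=3$, give
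\begin{equation}\label{e:sym}
\sE(f_b)\le\Cpc_{B(b,t/8)}(B(b,\rho))\le C_2\,\Gam(f_a)(B(b,t/8)).
\end{equation}
Let $z_1,\dots,z_n$ be $t/4$-separated points at distance $t$ from a point $o$. The balls $B(z_i,t/8)$ are disjoint. Using \eqref{e:sym} in both directions,
\[
n\,\sE(f_o)\le C_2\sum_i\sE(f_{z_i})\le C_2^2\,\sE(f_o).
\]
By Lemma \ref{l:pos}, $\sE(f_o)>0$, so $n\le C_2^2$.

Now take an $R/2$-separated subset of $B(o,R)$. At most one of its points lies in $B(o,R/8)$. For $1\le j\le7$, move those with $jR/8\le d(o,\cdot)<(j+1)R/8$ along geodesics to distance $jR/8$ from $o$. They remain $R/4$-separated. So the set has at most $1+7C_2^2$ points.
\end{proof}

\begin{proposition}\label{p:cap}
The EHI implies {\rm(CD)} and {\rm(CP)}.
\end{proposition}

\begin{proof}
Fix $k$ with $2^k\ge5A_H$, and let $A=4+2^kA_1$. Let $B=B(x,r)$ with $2AB\ne\sX$. If $f\ge0$ is admissible for $\Cpc_{AB}(B)$, then $\theta^{-1}(f\vee\psi_{B,A_1B})$ is admissible for $\Cpc_{AB}(2B)$. So (CD) follows from Lemma \ref{l:bump}. The positivity in (CP) follows from Lemma \ref{l:pos}.

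Let $u\in\sF$ take values in $[0,1]$, with $u=1$ on $E$ and $u=0$ on $F$. By connectedness there is $y$ with $d(x,y)=3r$. Replace $u$ by a minimizer of $\sE$ among $[0,1]$-valued functions which agree with $u$ off $B(y,r)$. This leaves $u$ unchanged on $2B$, does not increase $\Gam(u)(AB)$, and makes $u$ harmonic in $B(y,r)$. By the EHI, one of $u$ and $1-u$ is at least $1/(2C_H)$ on $b=B(y,r/A_H)$.

In the first case apply Lemma \ref{l:bump} to $2C_Hu$ and $\psi_{b,2^{k-1}A_1b}$. Since $2^kb\supset2B$, \eqref{e:spread} gives $\Cpc_{AB}(F)\le C\Gam(u)(AB)$. In the second case use $(\eta-u)_+$ in place of $u$, where $\eta$ is a cutoff function equal to $1$ on $AB$. This bounds $\Cpc_{AB}(E)$.
\end{proof}

\section{De Giorgi iteration with capacities}\label{s:dg}

In this section and the next we assume (MD), (CD) and (CP). Put $L=3A^2$, and call a ball $B$ \emph{small} if $2LB\neq\sX$. For such a ball and $E\subset2AB$, let
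\[
|E|_B=\Cpc_{LB}(E)/\Cpc_{LB}(2AB).
\]
By (CP) for the ball $3AB$, the denominator is positive, and $|E|_B=0$ only if $m(E)=0$.

We fix a small ball with centre $o$, and rescale $d$ and $\Gam$ so that its radius and the denominator both equal $1$. We write $B_r=B(o,r)$, $D=B_L$ and $|E|=\Cpc_D(E)$. For $u\in\sF_\loc(D)$ and $s>0$, (CP) for $B_2$ gives
\begin{equation}\label{e:cp}
\min\big\{|\{u\ge t+s\}\cap B_3|,\ |\{u\le t\}\cap B_3|\big\}\le Cs^{-p}\,\Gam(u)(B_{2A}).
\end{equation}

\begin{lemma}\label{l:ball}
There is $\beta\ge1$ such that $|B(y,\rho)|\ge c\rho^\beta$ for $y\in B_3$ and $\rho\le1$.
\end{lemma}

\begin{proof}
Let $b=B(y,s)$ with $s\le2A+3$, so that $Ab\subset D$ and $2Ab\neq\sX$. Let $f$ be admissible for $|b|$, and put $F=\{f\le1/2\}\cap2b$. By (CD), $\Cpc_{Ab}(F)\le C\Cpc_{Ab}(b)$. So (CP) gives $|F|\le\Cpc_{Ab}(F)\le C\sE(f)$. Also $|2b\setminus F|\le\sE(2f)$. Hence $|2b|\le C|b|$. Iterate until the ball contains $B_{2A}$.
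\end{proof}

We say that $u\in\sF_\loc(D)$ satisfies $P(r,t,s,a)$, where $s,a>0$, if
\[
|\{u>t\}\cap B_r|\le a\qquad\text{and}\qquad\Gam((u-t)_+)(B_r)\le s^pa .
\]
The next lemma cuts off such a function along a thin shell, at a cost much smaller than $a$. It uses Maz'ya's dyadic truncation \cite{Ma}, and plays a role similar to that of Whitney blending in \cite{EB}.

\begin{lemma}\label{l:cut}
There are $c_0,C_0$ with the following property. Let $1\le r<r'\le3$, and let $u$ satisfy $P(r',t,s,a)$ with $a\le c_0(r'-r)^\beta$. Put
\[
w=(u-t-s)_+,\qquad a'=C_0\,a^{1+1/\beta}/(r'-r).
\]
Then there are $\sigma,\rho>0$ with $r\le\sigma-2A\rho$ and $\sigma+2A\rho\le r'$ such that, for the shells
\[
S=\{|d(o,\cdot)-\sigma|<\rho\},\qquad T=\{|d(o,\cdot)-\sigma|<2A\rho\},
\]
there exist $\eta,g\in\sF_c(T)$ with
\begin{gather*}
0\le\eta\le1,\qquad\eta=1\text{ on }S\cap\{w>0\},\qquad\sE(\eta)\le a',\\
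0\le g\le w,\qquad g=w\text{ on }S,\qquad\sE(g)+\Gam(w)(T)\le s^pa' .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\rho=(C_1a)^{1/\beta}$, with $C_1$ chosen below, and $c_0=C_1^{-1}(4A)^{-\beta}$. Between the radii $r$ and $r'$ there is room for $n\ge(r'-r)/(8A\rho)$ disjoint shells $T$. Choose one with $\Gam((u-t)_+)(T)\le s^pa/n$.

Let $(y_i)$ be a maximal $\rho$-separated subset of $S$, and $b_i=B(y_i,\rho)$. The finitely many balls $Ab_i$ have closures in $T$, and have bounded overlap by (MD). For $k\ge0$ put
\[
E_{ik}=\{u>t+2^ks\}\cap b_i,\qquad F_{ik}=\{u\le t+2^{k-1}s\}\cap b_i .
\]
By (CP), the smaller of $\Cpc_{Ab_i}(E_{ik})$ and $\Cpc_{Ab_i}(F_{ik})$ is at most
\begin{equation}\label{e:band}
C(2^ks)^{-p}\,\Gam(u)\big(Ab_i\cap\{2^{k-1}s<u-t<2^ks\}\big),
\end{equation}
and this is at most $Ca$. On the other hand, Lemma \ref{l:ball} gives
\[
\Cpc_{Ab_i}(F_{ik})\ge|F_{ik}|\ge|b_i|-a\ge(cC_1-1)a .
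\]
So for large $C_1$ it is $\Cpc_{Ab_i}(E_{ik})$ that is bounded by \eqref{e:band}. Summing, we find $[0,1]$-valued $\eta_{ik}\in\sF_c(Ab_i)$, equal to $1$ on $E_{ik}$, with
\[
\sum_{i,k}2^{kp}\sE(\eta_{ik})\le Ca/n\le C'a^{1+1/\beta}/(r'-r).
\]
Take $\eta=\max_i\eta_{i0}$ and $g=w\wedge\sup_{i,k}2^{k+1}s\,\eta_{ik}$. The energy bounds follow from \eqref{e:lat}, and from (E4) applied to the finite maxima which increase to $g$.
\end{proof}

\begin{lemma}\label{l:cac}
Let $u\ge0$ be a $Q$-quasiminimizer in $D$, let $W\subset B_{2A}$ be open, and let $\lambda>0$. Then $\Gam(u)(\{u<\lambda\}\cap W)\le Q\lambda^p\,|\{u<\lambda\}\cap W|$.
\end{lemma}

\begin{proof}
Let $\eta$ be admissible for the capacity on the right, and take $\vp=(\lambda\eta-u)_+$. The set $\{\vp\ne0\}$ contains $\{u<\lambda\}\cap W$, and $u+\vp=\lambda\eta$ on it.
\end{proof}

\begin{lemma}\label{l:dg}
There are $c_1,c_2$ such that the following hold for every $Q$-quasiminimizer $u$ in $D$.

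\noindent{\rm(a)} If $u$ satisfies $P(2,t,s,c_1Q^{-\beta})$, then $u\le t+4s$ on $B_1$.

\noindent{\rm(b)} If $u\ge0$ and $|\{u<\lambda\}\cap B_2|\le c_2Q^{-\beta-1}$, then $u\ge\lambda/2$ on $B_1$.

\noindent{\rm(c)} $u$ is bounded on $B_1$. Hence quasiminimizers are locally bounded.
\end{lemma}

\begin{proof}
(a) In the setting of Lemma \ref{l:cut}, let $\vp=w$ on $B_\sigma$ and $\vp=g$ elsewhere. Since $g=w$ on $S$, Lemma \ref{l:glue} gives $\vp\in\sF_c(D)$. Also $0\le\vp\le w$, and $\vp=w$ on $B_{\sigma+\rho}$. Comparing $u$ with $u-\vp$,
\[
\Gam(w)(B_{\sigma+\rho})\le\Gam(u)(\{\vp\ne0\})\le Q\,\Gam(w-g)(T)\le2^pQs^pa'.
\]
Hence $\sE(\vp)\le CQs^pa'$, while $\vp\ge s$ on $\{u>t+2s\}\cap B_r$. So if $a\le c_0(r'-r)^\beta$, then
\[
P(r',t,s,a)\quad\text{implies}\quad P(r,t+2s,s/2,CQa').
\]
Let $a_n=c_1Q^{-\beta}2^{-\beta n}$. For small $c_1$ we have $a_n\le c_02^{-\beta(n+1)}$ and $CC_0Q2^{n+1}a_n^{1+1/\beta}\le a_{n+1}$. By induction $P(1+2^{-n},\,t+4s(1-2^{-n}),\,2^{-n}s,\,a_n)$ holds for all $n$. Therefore $|\{u>t+4s\}\cap B_1|=0$.

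(b) Apply (a) to $-u$ with $t=-\lambda$ and $s=\lambda/8$, using Lemma \ref{l:cac}.

(c) Choose $t_0$ with $|\{u\le t_0\}\cap B_3|>0$. By \eqref{e:cp}, $|\{u>t\}\cap B_3|\to0$ as $t\to\infty$. So (a) applies for large $t$ and $s$. The same holds for $-u$.
\end{proof}

Let $\Phi$ be the function on $(0,\infty)$ with $\Phi(2^j)=j$ for $j\in\bZ$, and linear in between.

\begin{lemma}\label{l:grow}
For $\delta>0$ there is $\Theta=\Theta(\delta,Q)$ such that if $u\ge0$ is a $Q$-quasiminimizer in $D$ and $|\{u>\lambda\}\cap B_2|\ge\delta$, then $u\ge\lambda/\Theta$ on $B_1$.
\end{lemma}

\begin{proof}
Take $\lambda=1$, and let $v=\Phi((u\vee2^{-n})\wedge1)$. By Lemma \ref{l:cac}, each of the $n$ dyadic bands contributes at most $2^pQ$ to $\Gam(v)(B_{2A})$. By \eqref{e:cp} for $v$, with $s=n$,
\[
\min\big\{|\{u\ge1\}\cap B_3|,\ |\{u\le2^{-n}\}\cap B_3|\big\}\le CQn^{1-p}.
\]
Choose $n$ so that the right side is less than both $\delta$ and $c_2Q^{-\beta-1}$, and use Lemma \ref{l:dg}(b).
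\end{proof}

The last step is the point selection argument of Krylov and Safonov \cite{KrS}. We record the constants, since we shall use it twice.

\begin{lemma}\label{l:pick}
Let $u\ge0$ be a $Q$-quasiminimizer in $B_{13L}\ne\sX$. Suppose there are $\gamma,K>0$ and a function $\Theta$ such that, for all $\lambda,\delta>0$ and all $b=B(y,\rho)\subset B_2$ with $\rho\le1$:
\begin{itemize}
\item[\rm(i)] if $|\{u>\lambda\}\cap2b|_b\ge\delta$, then $u\ge\lambda/\Theta(\delta)$ on $b$;
\item[\rm(ii)] if $u\ge\lambda$ on $b$, then $u\ge\rho^\gamma\lambda/K$ on $B_1$.
\end{itemize}
Then $\sup_{B_1}u\le C(\gamma)\,K\,\Theta\big(c(\gamma)Q^{-\beta-1}\big)\inf_{B_1}u$.
\end{lemma}

\begin{proof}
Let $u^*(y)=\lim_{\rho\to0}\sup_{B(y,\rho)}u$, so that $u\le u^*$ a.e. Let $M$ be the pointwise supremum of $(2-d(o,y))^\gamma u^*(y)$ over $y\in B_2$. Then $\sup_{B_1}u\le M<\infty$, and we may assume $M>0$. Choose $y$ where this expression exceeds $M/2$. Put $\lambda=u^*(y)$, $\rho=(2-d(o,y))/(2L)$ and $b=B(y,\rho)$. Then $u\le2^{\gamma+1}\lambda$ on $Lb$.

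Use the normalization belonging to $b$, and let $\delta=|\{u>\lambda/2\}\cap2b|_b$. Lemma \ref{l:cac}, applied to $2^{\gamma+1}\lambda-u$, shows that $u$ satisfies $P(2,\lambda/2,\lambda/16,2^{(\gamma+5)p}Q\delta)$. The conclusion of Lemma \ref{l:dg}(a) would give $u^*(y)\le3\lambda/4$, which is false. So $\delta\ge\delta_1:=c_12^{-(\gamma+5)p}Q^{-\beta-1}$. By (i) and (ii),
\[
\inf_{B_1}u\ge\frac{\rho^\gamma\lambda}{2K\Theta(\delta_1)}\ge\frac{M}{4(2L)^\gamma K\Theta(\delta_1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:char}]
Theorem \ref{t:md} and Proposition \ref{p:cap} show that (a) implies (b). Clearly (c) implies (a).

Assume (b), take $A'=13L$, and let $u\ge0$ be a $Q$-quasiminimizer in $B_{13L}$. If $B_{13L}=\sX$, then $\vp=-u$ is admissible, so $\Gam(u)=0$. By (CP), $u$ is locally constant, hence constant.

Otherwise all the balls $B(y,\rho)$ with $y\in B_2$ and $\rho\le6$ are small. Lemma \ref{l:grow} gives hypothesis (i) of Lemma \ref{l:pick}. Together with Lemma \ref{l:ball}, it also gives $\gamma=\gamma(Q)$ such that, for $\rho\le3$, the bound $u\ge\lambda$ on $B(y,\rho)$ implies $u\ge2^{-\gamma}\lambda$ on $B(y,2\rho)$. Doubling the radius until it lies in $[3,6)$ gives (ii) with $K=6^\gamma$. So (c) holds.
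\end{proof}

\section{The optimal Harnack constant}\label{s:opt}

We keep the notation of Section \ref{s:dg}; capacities still refer to $\sE$. Let $\sE'$ satisfy \eqref{e:comp}, and put $\ell=\Lambda^{1/p}$. Let $h$ be $\sE'$-harmonic in $D$, with $\inf_Dh>0$. By Lemma \ref{l:dom}, $h$ is a $\Lambda$-quasiminimizer for $\sE$, so it is locally bounded. Thus $v=\Phi(h)\in\sF_\loc(D)$, and $|v-\log_2h|\le1$. We first verify the logarithmic Caccioppoli inequality in our setting.

\begin{lemma}\label{l:log}
If $\eta\in\sF_c(D)$ and $0\le\eta\le1$, then $\Gam'(v)(\{\eta=1\})\le C\sE'(\eta)$, where $C$ depends only on $p$.
\end{lemma}

\begin{proof}
Let $Z_j=\{2^{j-1}\eta\le h<2^j\eta\}$, $x_j=\Gam'(h)(Z_j)^{1/p}$ and $y_j=\Gam'(\eta)(Z_j)^{1/p}$. The sets $Z_j$ lie in the support of $\eta$ and are empty for very negative $j$. So $I=\sum_j2^{-jp}x_j^p$ is finite. Comparing $h$ with $h+\tau(2^k\eta-h)_+$, for $0\le\tau\le1$, gives
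\[
\sum_{j\le k}x_j^p\le\sum_{j\le k}\big((1-\tau)x_j+\tau2^ky_j\big)^p .
\]
Differentiating at $\tau=0$ yields $x_k^p\le2^k\sum_{j\le k}x_j^{p-1}y_j$. Multiply by $2^{-kp}$ and sum over $k$. By H\"older's inequality,
\[
I\le C\sum_j(2^{-j}x_j)^{p-1}y_j\le C\,I^{1-1/p}\sE'(\eta)^{1/p}.
\]
Finally, $\Gam'(v)=2^{(1-j)p}\Gam'(h)$ on $Z_j\cap\{\eta=1\}$.
\end{proof}

The point of the next estimate is that the power of $\delta$ does not depend on $\Lambda$.

\begin{proposition}\label{p:weak}
If $|\{h>\lambda\}\cap B_2|\ge\delta>0$, then $h\ge e^{-C\ell}\delta^{C}\lambda$ on $B_1$.
\end{proposition}

\begin{proof}
Let $u$ be $v$ or $-v$. Let $P'(r,t,s,a)$ be the property $P(r,t,s,a)$ with $\Gam'$ in place of $\Gam$ in the second inequality. It implies $P(r,t,s,a)$.

\emph{Step 1.} Suppose that $P'(r',t,s,a)$ holds with $a\le c_0(r'-r)^\beta$, and take $\sigma,\eta,a'$ from Lemma \ref{l:cut}. For $j=1,2$ let
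\[
\zeta_j=\eta\vee\big(1\wedge s^{-1}(u-t-js)_+\big)\ \text{ on }B_\sigma,\qquad\zeta_j=\eta\ \text{ elsewhere}.
\]
The two formulas agree on $S$, so $\zeta_j\in\sF_c(D)$. We have $\sE'(\zeta_1)\le\Lambda a'+a$, and $\zeta_1=1$ on $\{u>t+2s\}\cap B_\sigma$. By Lemma \ref{l:log},
\[
\Gam'((u-t-2s)_+)(B_\sigma)\le C(\Lambda a'+a).
\]
Consequently $|\{u>t+3s\}\cap B_r|\le\sE(\zeta_2)\le a'+Cs^{-p}(\Lambda a'+a)$. So $P'(r,t+3s,s',a'')$ holds for every $s'\ge s/2$, where
\begin{equation}\label{e:rec}
a''=C(1+\Lambda s^{-p})a'+Cs^{-p}a .
\end{equation}

\emph{Step 2.} Let $\mu=\beta(p+1)$ and $K\ge1$. Put
\[
r_n=2+2^{-n},\quad s_n=2^{-n}K\ell+s_*,\quad t_{n+1}=t_n+3s_n,\quad a_n=\eps2^{-\mu n}.
\]
Since $\Lambda s_n^{-p}\le2^{np}$, the quantity \eqref{e:rec} at stage $n$ is at most $C(\eps^{1/\beta}+s_*^{-p})a_n$. Fix $s_*$ large and $\eps$ small, independently of $K$ and $\Lambda$, so that this is at most $a_{n+1}$. We also require $\eps<\min\{\frac12,c_02^{-\beta},|B_3|\}$, as Lemma \ref{l:ball} allows. By induction, $P'(3,t_0,s_0,\eps)$ implies $P'(r_n,t_n,s_n,a_n)$ for all $n$, and therefore
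\begin{equation}\label{e:tail}
|\{u>t_0+6K\ell+3s_*n\}\cap B_2|\le2^{-n-1}.
\end{equation}

\emph{Step 3.} By Lemma \ref{l:log}, $\Gam'(v)(B_{2A})\le C\Lambda$. Fix a constant $K$ so large that $\Gam'(v)(B_{2A})\le(K\ell)^p\eps$, and that the right side of \eqref{e:cp} for $v$ is at most $\eps$ when $s=K\ell$. Let
\[
t_*=\inf\{t:|\{v>t\}\cap B_3|\le\eps\},
\]
which is finite. Then $v$ satisfies $P'(3,t_*+1,s_0,\eps)$. Since $|\{v\ge t_*-1\}\cap B_3|>\eps$, \eqref{e:cp} shows that $-v$ satisfies $P'(3,-t_*+1+K\ell,s_0,\eps)$. By \eqref{e:tail},
\[
\big|\{|v-t_*|>C(\ell+n)\}\cap B_2\big|\le2^{-n},\qquad n\ge0 .
\]
Taking the least $n$ with $2^{-n}<\delta$ gives $\log_2\lambda\le t_*+C\ell+C\log(1/\delta)$. The least $n$ with $2^{-n}\le c_2\Lambda^{-\beta-1}$ is at most $C\ell$. So Lemma \ref{l:dg}(b) gives $\log_2h\ge t_*-C\ell$ on $B_1$. Combining these two bounds completes the proof.
\end{proof}

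\begin{proof}[Proof of Theorem \ref{t:main}]
By Section \ref{s:con}, (MD), (CD) and (CP) hold, with constants depending only on the stated data. Let $h\ge0$ be $\sE'$-harmonic in $B_{13L}$. If this ball is $\sX$, then $h$ is constant as before. Otherwise, by adding a constant which we later send to $0$, we may assume $\inf h>0$.

Proposition \ref{p:weak}, applied to $b$, gives hypothesis (i) of Lemma \ref{l:pick} with $\Theta(\delta)=e^{C\ell}\delta^{-C}$. Applied to $B_1$ and combined with Lemma \ref{l:ball}, it gives (ii) with $\gamma=C\beta$ and $K=e^{C'\ell}$. Lemma \ref{l:pick} with $Q=\Lambda$ now gives a Harnack constant of the form $Ce^{C\ell}\Lambda^C$, which is at most $e^{C''\ell}$. Optimality is shown in the next section.
\end{proof}

\section{Examples: Dirichlet forms, manifolds and graphs}\label{s:ex}

Consider a strongly local regular Dirichlet form, and let $\sF$ consist of the quasi-continuous Borel versions of the functions in its domain. With the usual energy measures, (E1), (E3) and (E4) are standard. Property (E2) follows from three facts:
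\begin{itemize}
\item the image of $\Gam(f)$ under $f$ is absolutely continuous \cite[Theorem 4.3.8]{CF};
\item an a.e.\ inequality for a quasi-continuous function on an open set holds quasi-everywhere there \cite[Lemma 2.1.4]{FOT};
\item energy measures charge no set of zero capacity \cite[Lemma 3.2.4]{FOT}.
\end{itemize}
Harmonic functions in the sense of \cite{BM} are harmonic in our sense, and the converse holds for bounded functions. Since Section \ref{s:con} uses only bounded functions, our theorems hold with either definition.

On a complete weighted Riemannian manifold, or the cable system of a connected locally finite weighted graph, we take $\sF=W^{1,p}(m)$ and $d\Gam(f)=|\nabla f|^pdm$. These are length spaces, and (E1)--(E4) are familiar properties of Sobolev functions.

\begin{proof}[Proof of Corollary \ref{c:man}]
In (a) the energies and the distances are comparable, so Theorem \ref{t:main} applies. In (b), let $u$ be a solution, $\vp\in\sF_c$ and $W=\{\vp\ne0\}$. Then
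\[
\int_W|\nabla u|^p\le\int_W\langle\sA(x,\nabla u),\nabla(u+\vp)\rangle\le K\int_W|\nabla u|^{p-1}|\nabla(u+\vp)|.
\]
By H\"older's inequality $u$ is a $K^p$-quasiminimizer, and Theorem \ref{t:char} applies.
\end{proof}

\begin{proof}[Optimality in Theorem \ref{t:main}]
We adapt the classical example $e^{\sqrt\Lambda x_1}\cos x_2$. On $\bR^2$ let
\[
\sE(f)=\int\big(|\partial_1f|^p+|\partial_2f|^p\big)dx,\qquad\sE'(f)=\int\big(|\partial_1f|^p+\Lambda|\partial_2f|^p\big)dx .
\]
The energy $\sE$ satisfies the EHI \cite{Se}. Given $A>1$, let $g>0$ be the first Dirichlet eigenfunction of the $p$-Laplacian on $(-A,A)$. Thus $(|g'|^{p-2}g')'=-(p-1)a^pg^{p-1}$ for some $a=a(p,A)>0$. The function $h=\exp(a\Lambda^{1/p}x_1)\,g(x_2)$ solves the Euler--Lagrange equation of $\sE'$, and is positive in $B(0,A)$. On $B(0,1)$ we have $\sup h\ge\exp(a\Lambda^{1/p})\inf h$.
\end{proof}

\section{The dumbbell condition}\label{s:dumb}

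In this section $p=2$. The \emph{dumbbell condition} of \cite[Section 7]{BM} requires that, for each ball $D=B(x_0,R)$, the conductances
\begin{equation}\label{e:db}
\Ceff\big(B(x,R/8),B(y,R/8);D\big),\qquad x,y\in B(x_0,R/2),\quad d(x,y)\ge R/3,
\end{equation}
are comparable to each other, with a constant independent of $D$. We shall join every such pair of balls in $\bR^3$ by a tube of large weight, while keeping tubes of similar size apart.

\begin{proof}[Proof of Theorem \ref{t:dumb}]
\emph{Step 1: segments.} A \emph{pair of level $k\ge0$} consists of two closed cubes of the grid $2^k\bZ^3$ whose distance lies in $[2^k,64\cdot2^k]$. Let $N$ be a large integer and $\delta=1000\cdot2^{-N}<1$. We claim that one can choose a segment joining the two cubes of each pair so that the following holds.
\begin{itemize}
\item[$(*)$] Each segment of level $k$ has distance at least $\delta2^k$ from the origin, and from every other segment with level in $[k,k+N)$.
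\end{itemize}
Consider one pair, scaled so that $2^k=1$, and choose the endpoints independently and uniformly in the two cubes. The segment comes within $\delta$ of a given line with probability at most $C\delta$. To see this, project along the line onto a plane, so that the line becomes $0$. The projected endpoints $Y,Y'$ have bounded densities. Given $Y$, the point $Y'$ must lie in a sector of area at most $C\delta/|Y|$, and $\mathbb E|Y|^{-1}\le C$.

Given finitely many pairs, treat them in order of decreasing level. At each stage the new segment must avoid the origin and at most $CN$ earlier segments. This is possible once $N$ is so large that $C'N\delta<1$. The constraints in $(*)$ are closed, so compactness gives a choice for all pairs at once.

\emph{Step 2: the weight.} Let $\eps=4^{-N}$. A \emph{tube} of level $k$ is the open $\eps2^k$-neighbourhood of a segment of level $k$. Let $Z$ be the complement of the union of all tubes; it contains $0$. Let $w$ be a smooth function comparable to $(1+\operatorname{dist}(\cdot,Z))^3$, obtained by mollification. Then $w(x)\le Cw(y)$ for $|x-y|\le1$. By \cite[Lemma 7.5]{BM}, a manifold with Ricci curvature bounded below and such a weight satisfies (LR). Clearly (MD) holds.

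\emph{Step 3: the dumbbell condition.} Let $\Delta=1+\operatorname{dist}(x_0,Z)$. If $R\le64$ or $R\le\Delta/2$, then $w\asymp\Delta^3$ on $D$. So all the conductances \eqref{e:db} are comparable to $\Delta^3R$.

Otherwise $w\le CR^3$ on $D$, and they are at most $CR^4$. Choose $k$ with $R/64<2^k\le R/32$. The cubes containing $x$ and $y$ form a pair of level $k$. Translates of its segment by vectors shorter than $\eps2^{k-1}$ join the two balls inside $D$, and $w\ge cR^3$ on them. Integrating along these translates gives the lower bound $cR^4$.

\emph{Step 4: isolated clusters.} Call two distinct tubes, of levels $j$ and $k$, \emph{near} if their distance is less than $\frac12\delta2^{j\wedge k}$. By $(*)$, the levels of near tubes differ by at least $N$. A tube of level $k$ has diameter at most $70\cdot2^k$. If it is near two tubes of higher level, then these are within $71\cdot2^k<\frac12\delta2^{k+N}$ of each other, so they are near or equal. Hence in a shortest chain of near tubes with given ends, the level has no interior local minimum.

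Let $T_k$ be the tube of a pair of level $k$ in which one cube contains $0$. Then $T_k\subset B(0,72\cdot2^k)$. By $(*)$, tubes of level at least $k+N$ avoid $B(0,999\cdot2^k)$, so $T_k$ is near no tube of higher level. The levels therefore decrease strictly along every shortest chain starting from $T_k$. It follows that the component $U_k$ of $\bR^3\setminus Z$ containing $T_k$ lies in $B(0,150\cdot2^k)$.

Let $f_k=1\wedge\operatorname{dist}(\cdot,\bR^3\setminus U_k)$. Its gradient is supported within distance $1$ of $Z$, where $w\le C$. Thus $\sE(f_k)\le C2^{3k}$.

\emph{Step 5: failure of the EHI.} Put $\rho=\eps2^k/10$. Let $a$ lie on the segment of $T_k$, and let $b$ lie on a segment of level $k$, with $400\cdot2^k\le|b|\le500\cdot2^k$. Let $\psi=\psi_{B(a,\rho),B(a,|a-b|-\rho)}$. For large $k$ the function $f_k$ is a competitor for $\psi$, so $\sE(\psi)\le C2^{3k}$.

Suppose the EHI holds. As $|a-b|/\rho$ is bounded, \eqref{e:move} gives $\psi\ge c$ on a ball of radius $\rho$ inside $B(b,8\rho)$. But $\psi=0$ on $B(b,\rho)$, and $w\ge c\rho^3$ on $B(b,8\rho)$. Hence $\sE(\psi)\ge c\rho^4\ge c'2^{4k}$, a contradiction for large $k$.
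\end{proof}

\begin{remark}
The construction uses that the ratio $1/8$ in \eqref{e:db} is fixed. Eriksson-Bique \cite[Section 1.1]{EB} asks whether a Poincar\'e inequality follows from volume doubling, capacity upper bounds, and matching lower bounds for the conductance between balls of every relative size. Theorem \ref{t:dumb} does not decide that question.
\end{remark}

\end{document}
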